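\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\SetKwFor{RepTimes}{repeat}{times}{end}
\SetAlgorithmName{Procedure}{procedure}{List of Procedures}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{The Competitive Ratio of Reordering Buffer Management\\
on the Line is Unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In reordering buffer management, a server in a metric space must visit a stream of items, and it may keep at most $k$ of them waiting at any time. On the line, where the problem models disk scheduling, it has been unknown for two decades whether a constant competitive ratio is achievable. The known upper bounds are logarithmic, while the best known lower bound is about $2.154$ and covers deterministic algorithms only. We prove that no constant ratio is achievable, even with randomization: on the line, the deterministic competitive ratio is $\Omega(\log k/\log\log k)$, and the randomized competitive ratio is $\Omega(\log\log k)$. Our deterministic bound also holds on weighted stars, where it matches the upper bound of Avigdor-Elgrabli and Rabani. It therefore determines the deterministic competitive ratio of the problem with non-uniform costs up to a constant factor. The proof adapts the recursive oblivious adversary that Ayyadevara and Chiplunkar designed for weighted $k$-server.
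\end{abstract}

\section{Introduction}

The reordering buffer management problem of R\"acke, Sohler, and Westermann~\cite{RSW02}, also called the sorting buffer problem, is a basic model of what can be saved by processing a stream out of order. Items arrive one after another at points of a metric space, and a server must visit the point of each item. It need not do so at once, because up to $k$ items can wait in a buffer. The objective is to minimize the distance that the server travels.

An online algorithm has to move the server without seeing the rest of the stream. It is $c$-\textit{competitive} if its (expected) cost on every input is at most $c\cdot\OPT+b$. Here $\OPT$ is the cost of the best offline solution with a buffer of the same size, and $b$ may depend on the metric and on $k$, but not on the input. The deterministic (resp.\ randomized) competitive ratio of the problem is the infimum of the values $c$ achieved by deterministic (resp.\ randomized) algorithms. Randomized algorithms are evaluated against an \textit{oblivious} adversary, who fixes the input before any coins are tossed.

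The problem is best understood on uniform metrics. Adamaszek, Czumaj, Englert, and R\"acke~\cite{ACER11} placed the deterministic ratio between $\Omega(\sqrt{\log k/\log\log k})$ and $O(\sqrt{\log k})$. They also proved a randomized lower bound of $\Omega(\log\log k)$, which Avigdor-Elgrabli and Rabani~\cite{AR13} matched. In the version with \textit{non-uniform costs}, items have colors, and switching to a color costs the weight of that color. This is the problem on the leaves of a weighted star. For arbitrary weights, Englert and Westermann~\cite{EW05} gave a deterministic $O(\log k)$-competitive algorithm, and Avigdor-Elgrabli and Rabani~\cite{AR15} improved the ratio to $O(\log k/\log\log k)$. Randomization achieves $O((\log\log k\gamma)^2)$, where $\gamma$ is the ratio of the largest weight to the smallest~\cite{AIMR15}. We know of no earlier lower bound for weighted stars beyond those inherited from uniform metrics. Algorithms for trees and general metrics appear in~\cite{ERW10,ER17,KR17}, and a variant in which waiting is charged for, and not capped, appears in~\cite{AGGP17}.

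\subsection{Reordering Buffers on the Line}

On the line, the server is the arm of a disk and the items are pending accesses. Khandekar and Pandit~\cite{KP06} gave a randomized $O(\log^2n)$-competitive algorithm for $n$ equally spaced points, and asked for lower bounds. Gamzu and Segev~\cite{GS09} improved the ratio to $O(\log n)$ with a deterministic algorithm. They also showed that no deterministic algorithm has ratio below $(2+\sqrt3)/\sqrt3\approx2.154$. For $n$ arbitrarily spaced points, the result of Englert and R\"acke~\cite{ER17} on trees gives a deterministic ratio of $O(\log n+\log k)$.

To our knowledge, the constant $2.154$ has not been improved. The bounds for uniform metrics do not carry over, because the line contains no large set of nearly equidistant points. Bienkowski et al.~\cite{BBJ18} showed that shrinking the buffer by a constant factor can raise the optimum on the line by a factor of $\Omega(\log n)$. This gives a lower bound only against an adversary with a larger buffer. For equal buffers, a constant ratio has remained possible. We rule it out.

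\begin{theorem}\label{thm_main}
On the line, the deterministic competitive ratio of reordering buffer management is $\Omega(\log k/\log\log k)$, and the randomized competitive ratio is $\Omega(\log\log k)$. Each bound holds on a suitable set of at most $2k+1$ points, and on $n$ equally spaced points whenever $n>k^{4k}$.
\end{theorem}

By~\cite{ER17}, the deterministic bound is tight up to a factor of $O(\log\log k)$ for line metrics with polynomially many points. For $n$ equally spaced points and a suitable $k$, the two bounds become $\Omega(\log\log n/\log\log\log n)$ and $\Omega(\log\log\log n)$. Our construction also works on a weighted star, and there it closes the gap.

\begin{corollary}\label{cor_star}
The deterministic competitive ratio of reordering buffer management with non-uniform costs is $\Theta(\log k/\log\log k)$.
\end{corollary}

In particular, arbitrary weights make the deterministic problem strictly harder than equal weights.

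\subsection{Comparison with Earlier Lower Bounds}

Our proof follows the plan of the randomized lower bound for weighted $k$-server by Ayyadevara and Chiplunkar~\cite{AC21}, which builds on the deterministic bound of Bansal, Eli\'a\v{s}, and Koumoutsos~\cite{BEK17}. Costs grow geometrically over a sequence of levels, and the strategy for one level calls the strategy for the level below many times. Independent random choices replace knowledge of the algorithm's state, and the contributions of all levels are added up. The adversary gains a logarithmic factor by investing in whatever stays useful the longest. Carrying out this plan for buffers requires the following changes.
\begin{enumerate}
\item The geometric costs belong to points, not to servers. The counterpart of a well-placed heavy server is a distant batch of items that has already been served. The space it frees makes all the activity at nearer points cheap.
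\item A server's position can be made useless by requesting other points. In contrast, an algorithm that serves a batch early stays ahead until the adversary serves the same batch. We dilute this lead by multiplying the size of the batch, and the adversary needs to serve the batch only once in many such steps. We owe the use of growing batches to Adamaszek et al.~\cite{ACER11}. Geometric distances let us make room for the growth by rebuilding all nearer batches at a negligible cost.
\item In~\cite{AC21}, the logarithmic gain comes from a coupon-collector argument at the top level. Here no single level frees enough space, so the adversary exploits unusually long waiting times at many levels at once.
\end{enumerate}
Metrics with rapidly increasing distances were used for $k$-server lower bounds by Karloff, Rabani, and Ravid~\cite{KRR94}. Our deterministic bound averages over several offline solutions, in the manner of Manasse, McGeoch, and Sleator~\cite{MMS88}.

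\section{Preliminaries}\label{sec_prelim}

We use the following form of the problem. After each arrival, the server may make any number of moves, and it serves all pending items at the points it visits. At most $k$ items may be pending when the next item arrives, and all items must be served in the end. The other common formulation repeatedly serves one of the first $k+1$ unserved items. An online algorithm in that formulation is one in ours. Conversely, in any solution in our sense, the $i$'th item served is among the first $i+k$ to arrive, so the same order is feasible there at no greater cost. Our lower bounds therefore apply to both.

Let $f,S,\beta\geq2$ be integers, to be fixed later. Put $K=16f$, assume $k\geq K^S$, and define
\[a=\left\lfloor\frac{k}{3f}\right\rfloor\text{,}\qquad D=k+a\text{.}\]
These choices ensure that
\begin{equation}\label{eqn_param}
K^{S-1}\leq a/2\qquad\text{and}\qquad3fa\leq k\leq6fa\text{.}
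\end{equation}
A \textit{ladder} consists of points $o,p_1,\ldots,p_D$ such that $p_\ell$ is at distance $\beta^\ell$ from $o$. We assume that the server starts at $o$, which affects only the additive constant. Theorem~\ref{thm_main} and Corollary~\ref{cor_star} will follow from the next two bounds.

\begin{restatable}{theorem}{thmrand}\label{thm_rand}
Let $\lambda$ be a positive integer, and let $f=16^\lambda$, $S=f^2$, and $\beta=f^2a$. On every metric containing a ladder, the randomized competitive ratio is at least $\lambda/192$.
\end{restatable}

\begin{restatable}{theorem}{thmdet}\label{thm_det}
Let $S=\beta=f\geq2$. On every metric containing a ladder, the deterministic competitive ratio is at least $f/40$.
\end{restatable}

For the first bound, we apply Yao's principle in the following form.

\begin{proposition}[Yao's principle]\label{prop_yao}
Suppose that, for arbitrarily large values of $C$, there is a distribution on inputs under which every deterministic online algorithm has expected cost at least $C$, while $\E[\OPT]\leq C/\alpha$. Then every randomized online algorithm has competitive ratio at least $\alpha$.
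\end{proposition}

\paragraph{Staged inputs.}
Both bounds use inputs of the same kind, which we call \textit{staged}. Each \textit{level} $\ell\in\{1,\ldots,D\}$ has a current \textit{stage} $s_\ell\in\{0,\ldots,S-1\}$. Its \textit{size} and its \textit{offset} are, respectively,
\[\mu_\ell=K^{s_\ell}\qquad\text{and}\qquad P_\ell=\sum_{i>\ell}\mu_i\text{.}\]
Level $\ell$ is \textit{active} if $P_\ell<D$. The input consists of rounds, and between two rounds a level may do one of the following.
\begin{itemize}
\item It may \textit{restart}, which sets its stage to $0$. All levels restart before the first round.
\item It may \textit{advance}, which increases its stage by $1$. An advance from stage $S-1$ is called a \textit{wrap}, and is carried out as a restart.
\end{itemize}
We require that whenever a level advances or restarts, all lower levels restart. Hence the offset of a level, and whether it is active, can change only when that level restarts.

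The items that have arrived at $p_\ell$ since the latest restart of level $\ell$ are \textit{live}, whether or not they have been served. A \textit{round} proceeds as follows. For each active level $\ell$ in turn, just enough items arrive at $p_\ell$ to bring the number of its live items to $\mu_\ell$. Then $k+1$ items arrive at $o$. The round includes the moves that the server makes after the last of these arrivals.

An \textit{epoch} of level $\ell$ is a maximal run of consecutive rounds between which the level neither advances nor restarts. The \textit{weight} of this epoch is $\beta^\ell$. Items arrive at $p_\ell$ only in the first round of an epoch. An epoch is \textit{closing} if its level is active and it ends with a restart or with the end of the input.

The next three lemmas hold for every staged input, and are proved in Appendix~\ref{app_staged}. The first says that the live items always overfill the buffer by a small margin.

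\begin{restatable}{lemma}{lemband}\label{lem_band}
Let $0\leq u\leq v\leq D$. In every round, the levels with $u\leq P_\ell<v$ have total size between $v-u-a$ and $v-u+a$. If $u=0$, their total size is at least $v$. In particular, the active levels have total size between $k+a$ and $k+2a$.
\end{restatable}

Fix a deterministic online algorithm, and denote its cost by $\ALG$. Level $\ell$ is \textit{fresh} in round $t$ if the algorithm's server has been at $p_\ell$ at some time between the start of the level's current epoch and the end of round $t$. Let $h_t$ be the largest $\beta^\ell$ such that the server is at $p_\ell$ at some time in round $t$, or $0$ if there is no such $\ell$. Since an advance multiplies the size by $K$, visits in earlier epochs free too little space to cover the margin. This gives the first part of the following lemma.

\begin{restatable}{lemma}{lemfresh}\label{lem_fresh}
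In every round, the fresh levels have total size at least $a/2$. Moreover, $\ALG\geq\frac12\sum_th_t$.
\end{restatable}

The adversary also has to keep some levels empty, but it can choose them with knowledge of the future.

\begin{restatable}{lemma}{lemselect}\label{lem_select}
Suppose that some epochs of active levels are selected so that, in every round, the levels whose current epochs are selected have total size at least $2a$. Then $\OPT\leq4(W_{\mathrm{sel}}+W_{\mathrm{cl}})$, where $W_{\mathrm{sel}}$ and $W_{\mathrm{cl}}$ are the total weights of the selected epochs and of the closing epochs, respectively.
\end{restatable}

\section{Adversarial Strategy and Analysis}\label{sec_rand}

Throughout this section, the parameters are those of Theorem~\ref{thm_rand}. The input is generated by the procedure \textsf{adversary}, which makes $R$ calls to the recursive procedure \textsf{strategy}. Here $R$ is an arbitrarily large integer.

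\medskip
\begin{algorithm}[H]
\caption{\textsf{adversary}}
\RepTimes{$R$}{
Call \textsf{strategy}$(D)$\;
}
\end{algorithm}

\begin{algorithm}[H]
\caption{\textsf{strategy}$(\ell)$}
\eIf{$\ell=0$}{
Issue one round with the current stages\;
}{
Restart level $\ell$\;
\RepTimes{$\beta$}{
Call \textsf{strategy}$(\ell-1)$\;
With probability $\mu_\ell/a$, advance level $\ell$\;
}
}
\end{algorithm}
\medskip

The result is a staged input with $T=R\beta^D$ rounds, and it does not depend on the algorithm. We call each recursive call made by \textsf{strategy}$(\ell)$ a \textit{slot} of level $\ell$. A slot consists of $\beta^{\ell-1}$ rounds and is followed by a \textit{toss}, which \textit{succeeds} if it calls for an advance. The last toss of a call has no effect on the input, since the level restarts before any further round. Formally, each slot has its own independent variable $\xi$, uniform on $[0,1]$, and the toss succeeds if $\xi\leq\mu_\ell/a$. The stages of a level are thus determined by the variables of that level alone. We write $\mu_\ell(t)$ for the size of level $\ell$ in round $t$.

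The success probability is chosen so that keeping a level empty has the same expected price per item and per round, whatever the level and its stage. The following identity makes this precise.

\begin{lemma}\label{lem_toss}
Fix a level $\ell$. Let $J(1),\ldots,J(T)$ be indicator variables that are constant on each slot of level $\ell$. Suppose that, on each slot, the pair $(J,\mu_\ell)$ is independent of that slot's variable $\xi$. Let $Y$ be the number of slots on which $J=1$ and whose toss succeeds. Then
\[\beta^\ell\cdot\E[Y]=\frac{\beta}{a}\cdot\E\left[\sum_{t=1}^TJ(t)\mu_\ell(t)\right]\text{.}\]
\end{lemma}

\begin{proof}
A slot contributes $\E[J\mu_\ell]/a$ to $\E[Y]$. It contributes $\beta^{\ell-1}\E[J\mu_\ell]$ to the expectation on the right.
\end{proof}

We begin with the cost of the algorithm.

\begin{restatable}{lemma}{lemalg}\label{lem_alg}
Every deterministic online algorithm satisfies $\E[\ALG]\geq\beta T/8$.
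\end{restatable}

The proof is in Appendix~\ref{app_alg}. In outline, the algorithm must always have fresh levels of total size $a/2$. It cannot foresee the tosses, so by Lemma~\ref{lem_toss} it pays $\Omega(\beta/a)$ per round for each unit of this size, no matter which levels it chooses.

We now turn to the adversary. It needs levels of total size $2a$, and the active levels offer $\Omega(f)$ times as much. It can therefore afford to use only epochs that last $\lambda=\Theta(\log f)$ times longer than expected.

\begin{lemma}\label{lem_adv}
The input generated by \textsf{adversary} satisfies $\E[\OPT]\leq24\beta T/\lambda$.
\end{lemma}

\begin{proof}
Call an epoch of level $\ell$ \textit{last} if it is the final epoch of its \textsf{strategy}$(\ell)$ call. Call it \textit{long} if it is last, or if it contains at least $\lambda a/\mu_\ell$ slots. An epoch that is not last ends with a successful toss.

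We select epochs level by level, from $D$ down to $1$. Let $V_\ell$ be the total size of the levels above $\ell$ whose current epochs are selected. Both $P_\ell$ and $V_\ell$ are constant during a \textsf{strategy}$(\ell)$ call, and both depend only on the variables of the levels above $\ell$. We select an epoch of level $\ell$ if $V_\ell<2a$ and one of the following holds.
\begin{itemize}
\item[(A)] $P_\ell<D-3a$, and the epoch is long.
\item[(B)] $D-3a\leq P_\ell<D$.
\end{itemize}
In every round, the selected levels have total size at least $2a$. Otherwise, all levels satisfying (B) would be selected, and by Lemma~\ref{lem_band} these alone have total size at least $2a$. Thus, Lemma~\ref{lem_select} applies. The total selected size is also at most $3a$, because the lowest selected level has $V_\ell<2a$ and $\mu_\ell\leq a$. We bound four groups of epochs.

\medskip\noindent\textit{Last epochs.} There are $T/\beta^\ell$ calls to \textsf{strategy}$(\ell)$, so the last epochs of all levels have total weight $DT$. By~\eqref{eqn_param}, $D\leq7fa=7\beta/f$. This weight is therefore at most $7\beta T/f$.

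\medskip\noindent\textit{Other closing epochs.} These end with a wrap of an active level. Within one call, the number of wraps is at most the number of successful tosses divided by $S$. Apply Lemma~\ref{lem_toss} to each level, with $J$ indicating that the level is active. By Lemma~\ref{lem_band}, the expected total weight of these epochs is at most
\[\frac1S\cdot\frac{\beta}{a}\cdot(k+2a)T\leq\frac{8f\beta T}{S}=\frac{8\beta T}{f}\text{.}\]

\noindent\textit{Other epochs selected under (A).} Such an epoch has at least $\lambda a\beta^{\ell-1}/\mu_\ell$ rounds. Its weight $\beta^\ell$ is therefore covered by charging $\beta\mu_\ell/(\lambda a)$ to each of its rounds. Since the selected size is at most $3a$, each round is charged at most $3\beta/\lambda$. These epochs have total weight at most $3\beta T/\lambda$.

\medskip\noindent\textit{Other epochs selected under (B).} Let $J_\ell(t)$ indicate that $V_\ell<2a$ and (B) holds in round $t$. This depends only on the variables of higher levels. Each epoch in this group ends with a successful toss, so by Lemma~\ref{lem_toss} the expected total weight of the group is at most
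\begin{equation}\label{eqn_fallback}
\frac{\beta}{a}\cdot\sum_{t=1}^T\E\left[\sum_{\ell=1}^DJ_\ell(t)\mu_\ell(t)\right]\text{.}
\end{equation}
Fix a round $t$. Let $L$ be the set of levels with offset less than $D-3a$, and let $Z$ be the total size of the levels in $L$ whose current epochs are long. Suppose $J_\ell(t)=1$ for some $\ell$. Then every $i\in L$ is above $\ell$ and has $V_i\leq V_\ell<2a$. All levels counted in $Z$ are then selected, so $Z\leq V_\ell<2a$. Consequently, the inner sum in~\eqref{eqn_fallback} is zero unless $Z<2a$, and it never exceeds $3a$.

To bound $\Pr[Z<2a]$, condition on all tosses made before round $t$. This fixes the sizes and the set $L$. By Lemma~\ref{lem_band} and~\eqref{eqn_param}, the total size of $L$ is at least $D-3a=k-2a\geq2fa$. The current epoch of a level $i$ is long if its next $\lceil\lambda a/\mu_i\rceil-1$ tosses fail or, when fewer remain in the current call, if all the remaining ones fail. We have $\mu_i/a\leq1/2$, and $1-p\geq4^{-p}$ for $0\leq p\leq1/2$. Hence the epoch is long with probability at least
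\[\left(1-\frac{\mu_i}{a}\right)^{\lambda a/\mu_i}\geq4^{-\lambda}\text{.}\]
Under our conditioning, the events that the current epochs are long are independent across levels. Therefore, $Z$ has conditional mean $m\geq4^{-\lambda}\cdot2fa=2\cdot4^\lambda a\geq8a$, and conditional variance at most $am$. By Chebyshev's inequality,
\[\Pr[Z<2a]\leq\frac{am}{(m/2)^2}=\frac{4a}{m}\leq\frac{2}{4^\lambda}\leq\frac{1}{2\lambda}\text{.}\]
It follows that~\eqref{eqn_fallback} is at most $3\beta T/(2\lambda)$.

\medskip
A last epoch may be both selected and closing, so we count the first group twice. Using $f\geq16\lambda$, we get
\[\E[W_{\mathrm{sel}}+W_{\mathrm{cl}}]\leq\beta T\left(\frac{14}{f}+\frac{8}{f}+\frac{3}{\lambda}+\frac{3}{2\lambda}\right)\leq\frac{6\beta T}{\lambda}\text{.}\]
Lemma~\ref{lem_select} completes the proof.
\end{proof}

\thmrand*

\begin{proof}
By Lemmas~\ref{lem_alg} and~\ref{lem_adv}, Proposition~\ref{prop_yao} applies with $C=\beta T/8$ and $\alpha=\lambda/192$. The value $C$ grows without bound with $R$.
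\end{proof}

\section{Adapting the Strategy to a Deterministic Algorithm}\label{sec_det}

Against a deterministic algorithm, the adversary has no need to guess. It always advances the highest level that the algorithm has just visited.

\thmdet*

\begin{proof}
We build a staged input with $T$ rounds. After each round $t<T$, let $x_t$ be the highest level whose point the algorithm visited in that round. We advance level $x_t$ and restart all lower levels. This ends the epoch of every level visited in round $t$. Hence a level is fresh in a round only if it is visited in that same round, and Lemma~\ref{lem_fresh} guarantees that $x_t$ exists. Put $W=\sum_{t<T}\beta^{x_t}$. Then $W\geq T-1$, and Lemma~\ref{lem_fresh} gives
\[\ALG\geq W/2\text{.}\]

Next, we bound the weight of the selected epochs. The epochs that begin with the first round have total weight at most $2\beta^D$. Those that begin right after round $t$ have total weight $\sum_{\ell\leq x_t}\beta^\ell\leq2\beta^{x_t}$. Thus, all epochs together weigh at most $2\beta^D+2W$. For each $c\in\{0,\ldots,f-1\}$, consider selecting the epochs during which
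\[3ac\leq P_\ell<3a(c+1)\text{.}\]
These are epochs of active levels, because $3af<D$. By Lemma~\ref{lem_band}, each of the $f$ selections satisfies the hypothesis of Lemma~\ref{lem_select}. The selections are disjoint, so one of them has
\[W_{\mathrm{sel}}\leq\frac{2\beta^D+2W}{f}\leq\beta^D+\frac{2W}{f}\text{.}\]

A closing epoch ends in one of three ways. Those that end with the input weigh at most $2\beta^D$ in total. Those that end because a higher level advances weigh at most $\sum_{t<T}2\beta^{x_t-1}=2W/\beta$. The rest end with a wrap. A wrap is the $S$'th advance of its level since the previous restart, so these weigh at most $W/S$. Therefore, $W_{\mathrm{cl}}\leq2\beta^D+3W/f$, and Lemma~\ref{lem_select} gives
\[\OPT\leq\frac{20W}{f}+12\beta^D\text{.}\]
The term $12\beta^D$ does not depend on $T$, while $W$ tends to infinity with $T$. The competitive ratio is thus at least $f/40$.
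\end{proof}

We can now derive the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $k$ be sufficiently large. For the deterministic bound, apply Theorem~\ref{thm_det} with the largest $f$ such that $(16f)^f\leq k$. This gives $f=\Theta(\log k/\log\log k)$. For the randomized bound, apply Theorem~\ref{thm_rand} with the largest $\lambda$ such that $f=16^\lambda$ satisfies $(16f)^{f^2}\leq k$. This gives $\lambda=\Theta(\log\log k)$. In both cases $D\leq2k$ and $\beta\leq k^2$. The points $0,\beta,\beta^2,\ldots,\beta^D$ form a ladder on the line. There are at most $2k+1$ of them, and they are integers between $0$ and $k^{4k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_star}]
Take a color $o$ of weight $2$, and colors $p_\ell$ of weight $2(\beta^\ell-1)$. Consider the star in which each color is a leaf whose edge has half the weight of the color. Its leaves form a ladder. The switching cost of any solution differs from the distance traveled in this star by at most an additive constant. Theorem~\ref{thm_det}, with $f$ chosen as above, gives the lower bound. The deterministic algorithm of Avigdor-Elgrabli and Rabani~\cite{AR15} is $O(\log k/\log\log k)$-competitive for arbitrary weights, which gives the upper bound.
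\end{proof}

\section{Concluding Remarks}

Our bounds show that the competitive ratio on the line is not constant, but they do not determine its growth in every regime. For line metrics with polynomially many points in $k$, the deterministic ratio is now known up to a factor of $O(\log\log k)$. For $n$ equally spaced points, a gap remains between $\Omega(\log\log n/\log\log\log n)$ and $O(\log n)$, and the gap for randomized algorithms is wider. By~\cite{AR15}, a better deterministic lower bound in terms of $k$ cannot be proved on a ladder alone, since a ladder on the line is within a constant factor of a weighted star.

Our inputs overfill the buffer by only $O(k/f)$ items. The construction therefore says nothing about algorithms whose buffer is larger than the adversary's by a constant factor. It would be interesting to know the best competitive ratio on the line with such augmentation.

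\appendix

\section{Properties of Staged Inputs}\label{app_staged}

\lemband*

\begin{proof}
The intervals $[P_\ell,P_\ell+\mu_\ell)$ partition $[0,\sum_\ell\mu_\ell)$. This range contains $[0,D)$, because there are $D$ levels and each has size at least $1$. By~\eqref{eqn_param}, each interval has length at most $a$. Hence the intervals whose left endpoints lie in $[u,v)$ are contained in $[u,v+a)$, and they cover $[u+a,v)$. If $u=0$, they cover all of $[0,v)$. The last claim is the case $u=0$ and $v=D=k+a$.
\end{proof}

\lemfresh*

\begin{proof}
Consider the end of a round. Let $M$ be the total size of the active levels, and let $F$ be the total size of the fresh levels. Suppose that level $\ell$ is active but not fresh. Then every live item that the algorithm has served at $p_\ell$ was served before the current epoch began. If this epoch began with a restart, there are no such items. If it began with an advance, there are at most $\mu_\ell/K$. In either case, at least $\mu_\ell-\mu_\ell/K$ items are pending at $p_\ell$. At most $k$ items are pending in all, so
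\[k\geq M-F-\frac{M}{K}\text{.}\]
By Lemma~\ref{lem_band} and~\eqref{eqn_param}, we have $M\geq k+a$ and $M/K\leq(6f+2)a/(16f)\leq a/2$. Therefore, $F\geq a/2$.

For the second claim, note that $k+1$ items arrive at $o$ in every round, so the server is at $o$ at some time in every round. It is at $o$ in round $t-1$ (or at the start, if $t=1$), and at distance $h_t$ from $o$ in round $t$. It thus travels at least $h_t$ during rounds $t-1$ and $t$ together. Summing over $t$ counts each move at most twice.
\end{proof}

\lemselect*

\begin{proof}
The offline server rests at $o$, where it serves items as they arrive. It leaves $o$ only for the following round trips.
\begin{enumerate}
\item At the end of each closing epoch of level $\ell$, it visits $p_\ell$.
\item Just before each selected epoch of level $\ell$, it visits $p_\ell$.
\item In the first round of each selected epoch of level $\ell$, it stays at $p_\ell$ while the items of that level arrive.
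\end{enumerate}
A round trip to $p_\ell$ costs $2\beta^\ell$, so the total cost is at most $2W_{\mathrm{cl}}+4W_{\mathrm{sel}}$.

Trips of the first kind ensure that only live items are ever pending during a round, and that all items are served in the end. Trips of the other two kinds ensure that no item waits at a level during a selected epoch. Hence, whenever an item arrives, the items already pending are live items of active levels whose current epochs are not selected. By Lemma~\ref{lem_band}, there are at most $(k+2a)-2a=k$ of them. The solution is therefore feasible.
\end{proof}

\section{Analysis of the Algorithm's Visits}\label{app_alg}

We use the parameters and the random input of Section~\ref{sec_rand}.

\lemalg*

\begin{proof}
Let $N_\ell$ be the number of rounds in which the algorithm's server is at $p_\ell$ at some time. In round $t$, the values $\beta^\ell$ of the levels visited add up to at most $2h_t$. By Lemma~\ref{lem_fresh},
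\begin{equation}\label{eqn_visits}
\sum_{\ell=1}^D\beta^\ell N_\ell\leq2\sum_{t=1}^Th_t\leq4\,\ALG\text{.}
\end{equation}

Let $J_\ell(t)$ indicate that level $\ell$ is fresh in the last round of the slot of level $\ell$ that contains round $t$. The algorithm is deterministic and online, so both $J_\ell$ and $\mu_\ell$ on a slot are determined by tosses made before the last round of that slot. They are thus independent of the variable $\xi$ of the slot, and Lemma~\ref{lem_toss} applies.

Let $Y_\ell$ be the number of slots of level $\ell$ on which $J_\ell=1$ and whose toss succeeds. Each such slot is the final slot of an epoch in which the server visited $p_\ell$, and distinct slots end distinct epochs. Hence $N_\ell\geq Y_\ell$.

A slot lies within one epoch, so a level that is fresh in round $t$ remains fresh until the end of the slot. Thus, $J_\ell(t)=1$ whenever level $\ell$ is fresh in round $t$. By Lemma~\ref{lem_fresh}, it follows that $\sum_\ell J_\ell(t)\mu_\ell(t)\geq a/2$ for every $t$. Combining this with~\eqref{eqn_visits} and Lemma~\ref{lem_toss}, we get
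\[4\,\E[\ALG]\geq\sum_{\ell=1}^D\beta^\ell\,\E[Y_\ell]=\frac{\beta}{a}\cdot\E\left[\sum_{t=1}^T\sum_{\ell=1}^DJ_\ell(t)\mu_\ell(t)\right]\geq\frac{\beta}{a}\cdot\frac{aT}{2}=\frac{\beta T}{2}\text{.}\qedhere\]
\end{proof}

\end{document}
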